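\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\viol}{viol}

\begin{document}

\title{Two-Query Locally Testable Codes\\ Approaching the Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Locally testable codes (LTCs) with constant relative distance and constant locality exist at every rate below $1$, but in the known constructions the locality grows as the rate approaches $1$. We show that over a large constant alphabet, two queries always suffice. For every $r$ and $\epsilon$ we construct explicit 2-query LTCs with rate $r$ and relative distance $1-r-\epsilon$. Nonlinearity is essential: we prove that the optimal rate of linear 2-query LTCs with relative distance $\delta$ is $(1-\delta)/(2-\delta)$. We also show that the least redundancy of a good $w$-query LTC over $q$ letters is $1/(w\log q)$ up to a logarithmic factor, and that binary linear LTCs approach the Gilbert--Varshamov bound with locality logarithmic in the gap.
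\end{abstract}

\section{Introduction}

A basic question in coding theory is how much rate and distance one must give up in exchange for local structure. For a locally testable code (LTC) \cite{GS}, the structure is a tester that reads $w$ symbols, accepts all codewords, and rejects any other word with probability at least proportional to its distance from the code. Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and Panteleev and Kalachev \cite{PK} constructed $c^3$-LTCs, in which the rate, the relative distance and the locality $w$ are all constant. Lin and Hsieh \cite{LH} gave another construction from lossless expanders. The main theorem of \cite{LH}, like that of \cite{DELLM}, provides for each rate $r<1$ some relative distance $\delta>0$ and some locality $w$. A quantum analogue was obtained recently \cite{GJ}.

The constants $\delta$ and $w$ have each been improved, but at the expense of the other parameters. The transformations of \cite{KMRS,GKORS} bring the distance close to the Singleton bound over large alphabets, and close to the Gilbert--Varshamov (GV) bound over $\FF_2$. The resulting locality is at least inversely proportional to the gap. In the other direction, First and Kaufman \cite{FK} constructed good 2-query LTCs, and First and Lazarovici \cite{FL} did so over every alphabet not excluded by \cite{BGS}. These codes have rate below $1/2$. In this work, we show that rate, distance and locality can be optimal at the same time.

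\subsection{Main results and technical tools}

Our main result (Theorem~\ref{thm:main}) is that, for every rate $r$, one can take $w=2$ and any $\delta<1-r$. The codes are explicit and nonlinear, and their alphabet has constant size.

We start from a high-rate LTC and amplify its distance by the method of Alon, Edmonds and Luby \cite{AEL}, as in \cite{KMRS}. We write every check as a linear relation $\sum_j a_j\phi_j=0$ among long integer vectors. Such a relation can be read off from the Gram matrix of the vectors. The Gram matrix is much shorter than the vectors, and each of its entries involves only two of them. So we can store it in the codeword at almost no cost, and verify it two symbols at a time. This use of the Euclidean norm goes back to Behrend \cite{Behrend} and Ruzsa and Szemer\'edi \cite{RS}. Abboud, Lewi and Williams \cite{ALW} used a similar squaring step to reduce $k$-SUM to $k$-Clique.

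We then ask what is possible with linear codes or smaller alphabets.
\begin{itemize}
\item For linear 2-query LTCs, the optimal rate is exactly $(1-\delta)/(2-\delta)$ (Theorems~\ref{thm:upper} and~\ref{thm:linear}).
\item If the tester reads $\Lambda=w\log q$ bits in total, the optimal rate lies between $1-O(\log\Lambda/\Lambda)$ and $1-\Omega(1/\Lambda)$ (Theorems~\ref{thm:upper} and~\ref{thm:alphabet}).
\item For binary linear codes, which is the setting of \cite{LH}, locality $O(\delta^{-1}\log(2/\eta))$ suffices for the redundancy to be within a factor $1+\eta$ of the GV bound (Theorem~\ref{thm:binary}). The dependence on $\delta$ is optimal, and the dependence on $\eta$ is exponentially better than before.
\end{itemize}

\subsection{Outline}

Section~\ref{sec:prelim} gives the definitions and the base code. Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:further} states the remaining results, which are proved in the appendices.

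\section{Preliminary}\label{sec:prelim}

Logarithms are in base $2$, and $h$ is the binary entropy function. Constants hidden by $O(\cdot)$ are absolute. We write $X\lesssim Y$ if $X\le cY$, where $c$ may depend on the fixed parameters of a code family, but not on the length or on the word under consideration.

\subsection{Error correcting codes}

Let $\Sigma$ be an alphabet with $q$ letters, and let $\dist$ denote the Hamming distance. A code $C\subseteq\Sigma^n$ has rate $(\log_q|C|)/n$. Its relative distance is the minimum of $\dist(x,x')/n$ over distinct codewords. The Singleton bound says that these two numbers sum to at most $1+1/n$. We call $C$ linear if $\Sigma$ is a vector space over a finite field and $C$ is a subspace of $\Sigma^n$.

A test of locality $w$ is a predicate on at most $w$ coordinates. Given a list of tests, $\viol(x)$ is the number of tests that $x$ fails.

\begin{definition}[LTC]
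A code $C\subseteq\Sigma^n$ is $(w,s)$-locally testable if there is a list of $m$ tests of locality $w$, passed by every codeword, such that
\[
\frac{\viol(x)}{m}\ge s\,\frac{\dist(x,C)}{n}\qquad\text{for all }x\in\Sigma^n .
\]
A family of $w$-query LTCs is a sequence of such codes with $n\to\infty$, where $\Sigma$, $w$ and the soundness $s>0$ are fixed.
\end{definition}

This is the strong notion of testability. For parity checks over $\FF_2$ it is the definition used in \cite{LH}. A family is explicit if its tests and an encoding map are computable in polynomial time. Objects of constant size may be found by exhaustive search.

The next lemma transfers soundness from a code to a re-encoding of it.

\begin{lemma}[Transfer]\label{lem:transfer}
Let $C\subseteq\Sigma^n$ have tests with $\dist(x,C)\lesssim\viol(x)$. Let $E:\Sigma^n\to\Gamma^N$ satisfy $\dist(E(x),E(x'))\lesssim\dist(x,x')$. Consider a list of $\lesssim N$ tests on $\Gamma^N$ that every word of $E(C)$ passes. Suppose that for each $y\in\Gamma^N$ there is $x\in\Sigma^n$ with
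\begin{equation}\label{eq:transfer}
\dist(y,E(x))+\viol(x)\lesssim\viol(y).
\end{equation}
Then $\dist(y,E(C))\lesssim\viol(y)$, so $E(C)$ has constant soundness.
\end{lemma}

\begin{proof}
Let $x'\in C$ be closest to $x$. Then $\dist(y,E(x'))\le\dist(y,E(x))+\dist(E(x),E(x'))\lesssim\dist(y,E(x))+\viol(x)$.
\end{proof}

\subsection{Graphs}

For each fixed even $D\ge4$ and all large $n$, there is an explicit $D$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $2\sqrt D$ \cite{Alon}. We call its bipartite double cover an $(n,D)$-expander. By the expander mixing lemma, the number of edges between a set $S$ of left vertices and a set $T$ of right vertices satisfies
\begin{equation}\label{eq:mixing}
e(S,T)\le \frac{D|S||T|}{n}+2\sqrt{D|S||T|}.
\end{equation}
We number the edges at each left vertex by $1,\dots,D$.

\subsection{The base code}

All our constructions start from the following version of the code in \cite{DELLM}. Because we need specific parameters, we include a proof in Appendix~\ref{app:base}.

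\begin{lemma}[Base code]\label{lem:base}
There is an absolute constant $c_0>0$ such that, for each integer $t\ge80$, there is an explicit infinite family of matrices $H\in\FF_2^{m\times n}$ with the following properties.
\begin{enumerate}
\item We have $m\le40n/t$. Each row has weight at most $t$, and each column has weight $20$.
\item The code $C=\ker H$ has relative distance at least $\delta_t=c_0t^{-8}$.
\item We have $\dist(x,C)\lesssim|Hx|$ for all $x$.
\item There are two partitions of $[n]$ into blocks, all of the same constant size, such that each row is supported inside a block of one of them.
\end{enumerate}
\end{lemma}

We identify a row of $H$ with its support. For an $\FF_2$-vector space $U$ of constant dimension, let $C\otimes U=\{x\in U^n:Hx=0\}$, with one test for each row. By considering each coordinate of $U$ separately, we see that this code has rate at least $1-40/t$, has relative distance at least $\delta_t$, and satisfies $\dist(x,C\otimes U)\lesssim\viol(x)$.

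\section{Main Result: Two-query LTCs at the Singleton bound}\label{sec:main}

\begin{theorem}[Two-query LTC]\label{thm:main}
There is an absolute constant $c$ such that the following holds. For all $0<r<1$, $0<\epsilon<1-r$ and $q\ge2^{(2/\epsilon)^c}$, there is an explicit family of 2-query LTCs over $q$ letters with rate at least $r$ and relative distance at least $1-r-\epsilon$.
\end{theorem}

The locality cannot be lowered. Tests of locality $1$ define a product set, which has distance $1$ unless it is a single word.

\subsection{Construction of the LTCs}

The tester is based on the following observation.

\begin{lemma}[Gram test]\label{lem:gram}
Let $\phi_1,\dots,\phi_\rho$ be integer vectors of equal length, let $a\in\ZZ^\rho$, and let $M^1,\dots,M^\rho$ be $\rho\times\rho$ matrices. The conditions
\begin{equation}\label{eq:gram}
M^j=M^{j'},\qquad (M^j)_{jj'}=\langle\phi_j,\phi_{j'}\rangle,\qquad a^{\top}M^ja=0
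\end{equation}
hold for all $j,j'\in[\rho]$ if and only if $\sum_ja_j\phi_j=0$ and every $M^j$ is the Gram matrix of $\phi_1,\dots,\phi_\rho$.
\end{lemma}

\begin{proof}
The first two conditions say that every $M^j$ is the Gram matrix. In that case $a^{\top}M^ja=\|\sum_ja_j\phi_j\|_2^2$.
\end{proof}

We first fix the parameters. Let $\gamma=\epsilon/8$. Let $t\ge80$ be the least integer with $41(\log t)/t\le\gamma$, and let $D$ be the least even integer with $D\ge\max(t,4/(\gamma^2\delta_t))$. Set
\[
k=\lceil(r+6\gamma)D\rceil,\qquad u=\Big\lceil\frac{D^2+1}{\gamma}\Big\rceil,\qquad \ell=\Big\lfloor\frac{\log q}{(1+3\gamma)Du}\Big\rfloor,\qquad b=\ell u .
\]
Note that $k<D$, and that $t,D,u$ are polynomial in $1/\gamma$. By the choice of $c$, we may assume that $\ell$ exceeds any fixed polynomial in $1/\gamma$.

Take $H$ and $C$ from Lemma~\ref{lem:base}, and take an $(n,D)$-expander. Its left vertices are the coordinates of $C$. Its right vertices are the symbols of the new code. Let $U=(\FF_2^b)^k$, and write $x\in U^n$ as $(x_{i,e})_{i\in[n],e\in[k]}$ with $x_{i,e}\in\{0,1\}^b$. The word $E(x)$ stores three kinds of data.

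\begin{itemize}
\item \emph{Values.} For $e\le k$, read $x_{i,e}$ as a vector $v_{i,e}\in\{0,\dots,2^u-1\}^\ell$. For $k<e\le D$, define $v_{i,e}\in\ZZ^\ell$ by
\begin{equation}\label{eq:rel1}
\sum_{j=0}^k(-1)^j\binom kj v_{i,e-j}=0 .
\end{equation}
Thus $e\mapsto v_{i,e}$ is a polynomial of degree less than $k$. Each step of the recursion multiplies the largest absolute value by at most $2^k$, so all entries have absolute value less than $2^{u+D^2}$. We store $v_{i,e}$ in the symbol at the end of the $e$-th edge of $i$.

\item \emph{Carries.} For each row $R$ of $H$ and each $e\le k$, let $z_{R,e}=\lfloor\frac12\sum_{i\in R}x_{i,e}\rfloor\in\{0,\dots,t-1\}^b$, where the sum is taken in $\ZZ^b$. Then $x$ satisfies the row $R$ exactly when
\begin{equation}\label{eq:rel2}
\sum_{i\in R}x_{i,e}-2z_{R,e}=0\quad\text{in }\ZZ^b
\end{equation}
for all $e\le k$. We distribute the carries evenly, so each symbol stores at most $40k/t+1\le41D/t$ of them.

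\item \emph{Gram matrices.} Call each instance of \eqref{eq:rel1} or \eqref{eq:rel2} a relation. Each vector in a relation is held by one symbol, where $x_{i,e}$ is held by the symbol that stores $v_{i,e}$. Every symbol that holds a vector of a relation also stores the Gram matrix of all vectors in that relation.
\end{itemize}

Next, we count the bits in one symbol. The values take at most $D\ell(u+D^2+1)\le(1+\gamma)Db$ bits. The carries take at most $(41D/t)\,b\log t\le\gamma Db$ bits. The symbol takes part in $O(D^2)$ relations, each with at most $D+1$ vectors, and an inner product takes $O(u+\log\ell)$ bits. So the Gram matrices take $O(D^4(u+\log\ell))$ bits. This is at most $\gamma Db$, because $\ell$ is large.

Hence a symbol has at most $2^{(1+3\gamma)Db}\le q$ possible contents within the stated ranges. We fix an injection from these contents to the alphabet, and call the letters in its image legal.

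The code is $E(C\otimes U)$. It has one test for each relation and each pair $(j,j')$ of vectors in that relation, including $j=j'$. The test reads the symbols that hold the two vectors. It checks that they are legal and that \eqref{eq:gram} holds for the vectors and matrices stored there.

\subsection{Proof of Theorem~\ref{thm:main}}

The family is explicit and its length $n$ is unbounded by Lemma~\ref{lem:base}. We verify the other four properties.

\begin{proof}[Proof of rate]
The map $E$ is injective, so the code has at least $2^{(1-\gamma)nkb}$ words. Since $\ell\ge1/\gamma$, we have $\log q\le(1+3\gamma)(1+1/\ell)Db\le(1+5\gamma)Db$. The rate is therefore at least
\[
\frac{1-\gamma}{1+5\gamma}\cdot\frac kD\ge\frac kD-6\gamma\ge r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of distance]
Let $x\ne x'$ be in $C\otimes U$. Let $S$ be the set of coordinates where they differ, so $|S|\ge\delta_tn$. Let $T$ be the set of symbols where $E(x)$ and $E(x')$ differ. For $i\in S$ the two polynomials are distinct, so at least $D-k+1$ edges of $i$ end in $T$. Dividing \eqref{eq:mixing} by $D|S|$ gives
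\[
\frac{|T|}{n}\ge\frac{D-k+1}{D}-\frac{2}{\sqrt{D\delta_t}}\ge1-r-7\gamma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of locality]
There are $\lesssim n$ tests, and each reads at most two symbols. Every codeword passes them by Lemma~\ref{lem:gram}.
\end{proof}

\begin{proof}[Proof of soundness]
Changing one coordinate of $x$ changes a bounded number of symbols of $E(x)$. By Lemma~\ref{lem:transfer}, it remains to verify \eqref{eq:transfer}.

Given $y$, read each $x_{i,e}$ from the symbol that holds it, and use $0$ if that symbol is illegal. Call a relation bad if one of its tests fails. There are at most $\viol(y)$ bad relations. By Lemma~\ref{lem:gram}, every other relation holds for the stored vectors, and all copies of its Gram matrix are correct.

Suppose that no relation \eqref{eq:rel1} belonging to $i$ is bad. Then the stored vectors $v_{i,1},\dots,v_{i,D}$ and the Gram matrices of these relations agree with $E(x)$. Similarly, suppose that the relation \eqref{eq:rel2} for $(R,e)$ is not bad. Then $\sum_{i\in R}x_{i,e}$ is even, and the stored carry and Gram matrices agree with $E(x)$.

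So each bad relation accounts for a bounded number of symbols where $y$ differs from $E(x)$, and for at most one row violated by $x$. There are no other differences or violations. This proves \eqref{eq:transfer}.
\end{proof}

\section{Further Results: Linear codes and smaller alphabets}\label{sec:further}

The codes of Theorem~\ref{thm:main} are nonlinear and have a large alphabet. The following bounds, proved in Appendix~\ref{app:upper}, show that both features are necessary. They adapt the arguments of \cite{PPZ,Rad} for part (a) and of \cite{Gallager,SU} for parts (b) and (c).

\begin{theorem}[Upper bounds]\label{thm:upper}
Consider a family of $w$-query LTCs over $q$ letters with rate at least $r$ and relative distance at least $\delta\in(0,1)$.
\begin{enumerate}
\item[(a)] We have $r\le1-\delta-\dfrac{(1-\delta)^w}{2w\ln q}\le1-\dfrac1{2w\ln q}$.
\item[(b)] If the codes are linear, then $r\le1-\dfrac{\delta}{1-(1-\delta)^w}$. For $w=2$ this reads $r\le\dfrac{1-\delta}{2-\delta}$.
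\item[(c)] If the codes are binary and linear, and $r\ge1-2h(\delta)$, then $w\ge1/(15\delta)$.
\end{enumerate}
\end{theorem}

In particular, Theorem~\ref{thm:main} requires $q\ge2^{\Omega(r^2/\epsilon)}$. The next three theorems match or nearly match parts (b), (a) and (c), respectively. They are proved in Appendices~\ref{app:linear}, \ref{app:alphabet} and~\ref{app:binary}.

\begin{theorem}[Linear two-query LTC]\label{thm:linear}
For all $0<\delta<1$ and $r<(1-\delta)/(2-\delta)$, there is an explicit family of linear 2-query LTCs with rate at least $r$ and relative distance at least $\delta$.
\end{theorem}

\begin{theorem}[Every alphabet]\label{thm:alphabet}
There is an absolute constant $c$ such that the following holds. For all $w,q\ge2$ with $\Lambda=w\log q\ge c$, there is an explicit family of $w$-query LTCs over $q$ letters with constant relative distance and rate at least $1-c(\log\Lambda)/\Lambda$.
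\end{theorem}

\begin{theorem}[Binary linear LTC]\label{thm:binary}
Let $0<\delta<1/2$ and $0<\eta\le1$ satisfy $(1+\eta)h(\delta)<1$. There is a family of binary linear LTCs with relative distance at least $\delta$, rate at least $1-(1+\eta)h(\delta)$, and locality $O(\delta^{-1}\log(2/\eta))$.
\end{theorem}

Like the earlier codes at the GV bound \cite{GKORS,DELLM}, the codes of Theorem~\ref{thm:binary} come from a randomized construction.

\section{Conclusion}

\subsection{Summary}

We determined the optimal trade-off between rate and distance for 2-query LTCs over large constant alphabets. It is $r=1-\delta$ in general and $r=(1-\delta)/(2-\delta)$ for linear codes. We also obtained nearly optimal redundancy for a given alphabet and locality, and binary linear LTCs of small locality near the GV bound.

\subsection{Discussion}

The 2-query codes of \cite{FK} store overlapping local views and compare them. They are linear, so Theorem~\ref{thm:upper}(b) keeps their rate below $1/2$, and the concatenation in \cite{FL} lowers it further. In our codes, two symbols that are compared have only a short summary in common. Behrend's construction was recently used in a different way to beat linear codes of fixed minimum distance \cite{Yek}.

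To reach a gap $\eta$ from the Singleton or GV bound, the method of \cite{KMRS,GKORS} starts from an LTC of rate $1-O(\eta)$. A binary LTC of this rate already has locality $\Omega(1/\eta)$ by Theorem~\ref{thm:upper}(a). In Theorem~\ref{thm:binary} the base code does not depend on $\eta$. Its parity bits are randomized, so they contribute to the distance like the other parity bits.

We use the base code of \cite{DELLM} because Theorems~\ref{thm:alphabet} and~\ref{thm:binary} need a column weight that is independent of the rate. The conditions on the two expanders in \cite{LH} make the column weight grow as the rate approaches $1$.

\subsection{Future work}

Several gaps remain. Our soundness is a positive constant that depends on the other parameters, and we have not optimized it. We do not know whether the factor $\log\Lambda$ in Theorem~\ref{thm:alphabet} is needed, or whether $q=2^{O(1/\epsilon)}$ is possible in Theorem~\ref{thm:main}. It is also open whether linear LTCs attain Theorem~\ref{thm:upper}(b) for all $\delta$ when $w\ge3$.

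\appendices

\section{Construction of the base code}\label{app:base}

Here we prove Lemma~\ref{lem:base}. The construction and the local correction argument follow \cite{DELLM}, on the four-partite complex used in \cite{PK,LH,LZ}. Throughout, $\alpha=1/(1100t^2)$ and $\kappa=\alpha^2/20$.

\subsection{The local code}

\begin{lemma}\label{lem:local}
For every $\Delta\ge t$ there is a binary matrix $H_0$ with $\Delta$ columns of weight $5$ and at most $10\Delta/t$ rows of weight at most $t$, such that $|H_0x|\ge|x|$ whenever $|x|\le\alpha\Delta$.
\end{lemma}

\begin{proof}
Partition $[\Delta]$ into at most $2\Delta/t$ parts of size at most $t$. The rows of $H_0$ are the preimages of the parts under five independent random permutations.

Fix a set of $j\le\alpha\Delta$ columns and reveal their $5j$ images one at a time. Each image lands in a part already hit under the same permutation with probability at most $2jt/\Delta$. If this happens at most $2j$ times, then at least $j$ rows meet the set exactly once. So the failure probability is at most
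\[
\sum_{1\le j\le\alpha\Delta}\Big(\frac{e\Delta}{j}\Big)^j2^{5j}\Big(\frac{2jt}{\Delta}\Big)^{2j}\le\sum_{j\ge1}(128e\,t^2\alpha)^j\le\sum_{j\ge1}3^{-j}<1.\qedhere
\]
\end{proof}

The code $C_0=\ker H_0$ has distance greater than $\alpha\Delta$. The next lemma is a form of the robustness theorem of \cite{DSW}.

\begin{lemma}[Agreement]\label{lem:agree}
Let $X,Y\in\FF_2^{\Delta\times\Delta}$, where the rows of $X$ and the columns of $Y$ lie in $C_0$. There is $Z\in C_0\otimes C_0$ such that the number of rows where $Z\ne X$, plus the number of columns where $Z\ne Y$, is at most $|X-Y|/(\kappa\Delta)$.
\end{lemma}

\begin{proof}
Let $\nu=|X-Y|$. If $\nu\ge2\kappa\Delta^2$, take $Z=0$. So assume $\nu<\alpha^2\Delta^2/10$.

The matrix $(X-Y)H_0^\top=YH_0^\top$ has weight at most $5\nu$, and its columns lie in $C_0$. So the number $\zeta$ of its nonzero columns satisfies $\zeta\le5\nu/(\alpha\Delta)<\alpha\Delta/2$. Every $x$ in the row span of $X-Y$ has $|H_0x|\le\zeta$. By Lemma~\ref{lem:local}, either $|x|\le\zeta$ or $|x|>\alpha\Delta$.

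Since $2\zeta<\alpha\Delta$, the vectors of the first kind form a subspace. Let $J$ be the union of their supports. A random vector of this subspace has expected weight $|J|/2$, so $|J|\le2\zeta$. Let $I$ index the rows of $X-Y$ of the second kind, so $|I|\le\nu/(\alpha\Delta)$. Both $I$ and $J$ have size less than $\alpha\Delta$.

The matrices $X$ and $Y$ agree on $I^c\times J^c$. Their common restriction lies in the tensor product of the two punctured codes, so it extends to some $Z\in C_0\otimes C_0$. By the distance of $C_0$, the matrix $Z$ equals $X$ on the rows outside $I$ and equals $Y$ on the columns outside $J$. Finally, $|I|+|J|\le11\nu/(\alpha\Delta)\le\nu/(\kappa\Delta)$.
\end{proof}

\subsection{The global code}

Fix a prime $p\equiv1\pmod4$ with $\Delta=p+1\ge64/\kappa^2$. For each large prime $p'\equiv1\pmod{4p}$, the group $G=\mathrm{PSL}_2(\FF_{p'})$ has an explicit symmetric generating set $A$ of size $\Delta$ whose Cayley graph has all nontrivial eigenvalues at most $2\sqrt p\le\kappa\Delta/4$ in absolute value \cite{LPS}.

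The vertex set is $G\times\{0,1\}^2$. For $a,b\in A$ and $j\in\{0,1\}$, we join $(g,0j)$ to $(ag,1j)$ and $(g,j0)$ to $(gb,j1)$. Each triple $(g,a,b)$ is a square with corners $(g,00)$, $(ag,10)$, $(gb,01)$ and $(agb,11)$. The squares at a vertex form a matrix indexed by $(a,b)$. Its rows and columns correspond to the $2\Delta$ edges at that vertex. The two ends of an edge index the $\Delta$ squares on it in the same way.

\begin{lemma}\label{lem:spectral}
Let $\mathcal A$ be the adjacency matrix of this graph. If a nonzero function $f\ge0$ on the vertices satisfies $\mathcal Af\ge\kappa\Delta f$ pointwise, then its support $S$ has size at least $\kappa|G|$.
\end{lemma}

\begin{proof}
Let $F_\sigma$ be the sum of $f$ over the vertices of type $\sigma$. We apply the eigenvalue bound to each of the four bipartite graphs between adjacent types. This gives
\[
\kappa\Delta\|f\|_2^2\le\langle f,\mathcal Af\rangle\le\frac{\kappa\Delta}{2}\|f\|_2^2+\frac{2\Delta}{|G|}(F_{00}+F_{11})(F_{01}+F_{10}).
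\]
The product of the two sums is at most $\|f\|_1^2/4\le|S|\,\|f\|_2^2/4$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Put a bit on each of the $n=|G|\Delta^2$ squares, and impose $H_0$ on each of the $4|G|\Delta$ edges. This gives property 1. For property 4, group the squares by their corner of type $00$, and again by their corner of type $11$. Every edge has an end of one of these types.

For property 2, take a nonzero codeword. Its view at each vertex lies in $C_0\otimes C_0$. A nonzero view has more than $\alpha\Delta$ nonzero rows, so Lemma~\ref{lem:spectral} applies to the indicator of the vertices with nonzero view. Each such view has weight at least $\alpha^2\Delta^2$, and each square has four corners. Hence the codeword has weight at least $\kappa\alpha^2n/4=\alpha^4n/80$.

For property 3, fix $x$. Let $W_v$ be the view of $x$ at $v$ if this view lies in $C_0\otimes C_0$, and let $W_v=0$ otherwise. The second case occurs for at most $2|Hx|$ vertices. Call an edge $vv'$ disputed if $W_v$ and $W_{v'}$ differ on it. At most $4\Delta|Hx|$ edges are disputed. As long as replacing one $W_v$ by another element of $C_0\otimes C_0$ reduces their number, we do so. This stops within $4\Delta|Hx|$ steps.

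Let $f(v)$ be the final number of disputed edges at $v$. Form $X$ from the rows proposed by the neighbors of $v$, and $Y$ from the columns proposed by them. Since no replacement helps, Lemma~\ref{lem:agree} gives $\kappa\Delta f(v)\le|X-Y|$. If $X$ and $Y$ differ on a square, then one of the two neighbors of $v$ in that square disagrees there with the fourth corner. This neighbor and the resulting disputed edge determine the square. So $|X-Y|\le(\mathcal Af)(v)$.

The support of $f$ has size at most $8\Delta|Hx|$. If $f\ne0$, then Lemma~\ref{lem:spectral} gives $8\Delta|Hx|\ge\kappa|G|$, so $\dist(x,C)\le n\lesssim|Hx|$. If $f=0$, then the $W_v$ are the views of a codeword. This codeword differs from $x$ on at most $\Delta^2(2+4\Delta)|Hx|$ squares.
\end{proof}

\section{Proof of the upper bounds}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
Let $X$ be a uniform codeword. Order the coordinates by independent uniform times $\tau_i\in[0,1]$. Let $N_i$ be the number of letters that occur at coordinate $i$ among the codewords that agree with $X$ on all earlier coordinates. The chain rule for entropy gives $\log_q|C|\le\sum_i\EE\log_qN_i$.

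Fix $X$ and $\tau_i=p$. Replacing $X_i$ by another letter $a$ gives a non-codeword, which fails some test. This test reads $i$ and at most $w-1$ other coordinates. With probability at least $p^{w-1}$ they all precede $i$, and then $a$ is not counted in $N_i$. So $\EE N_i\le q-(q-1)p^{w-1}\le q(1-p^{w-1}/2)$. By Jensen's inequality,
\[
\EE\log_qN_i\le1-\frac{p^{w-1}}{2\ln q}.
\]
If $p>1-\delta$, then with probability $1-o(1)$ more than $(1-\delta)n$ coordinates precede $i$, which forces $N_i=1$. Integrating over $p$ gives the first inequality. The second follows from $(1-\delta)^w\ge1-w\delta$ and $2\ln q>1$.
\end{proof}

For the other two parts, let $C$ be linear. A word that is orthogonal to all dual codewords supported on at most $w$ symbols agrees with some codeword on every set of $w$ symbols. So it passes all tests and lies in $C$. Hence $C^\perp$ has a basis of vectors that are each supported on at most $w$ symbols.

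\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
Let the alphabet have dimension $g$, and let $r_n$ be the rate. Keep each coordinate independently with probability $p>1-\delta$, and call the resulting set $S$. With probability $1-o(1)$, restriction to $S$ is injective on $C$. The dimension of $C|_S$ is at most $g|S|$ minus the number of basis vectors supported in $S$. Taking expectations gives $r_n\le p-p^w(1-r_n)+o(1)$, that is, $(1-r_n)(1-p^w)\ge1-p-o(1)$. Now let $n\to\infty$ and $p\to1-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(c)]
Take a vector of independent Bernoulli$(\delta/3)$ bits. With probability $1-o(1)$ its weight is below $\delta n/2$, so it can be recovered from its syndrome in the above basis. The syndrome has at most $2h(\delta)n$ bits, and each equals $1$ with probability at most $w\delta/3$. By Fano's inequality,
\[
h(\delta/3)\le2h(\delta)\,h(\min(w\delta/3,1/2)).
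\]
Since $h(\delta/3)\ge h(\delta)/3$ and $h(1/45)<1/6$, we obtain $w\delta/3\ge1/45$.
\end{proof}

\section{Proof of Theorem~\ref{thm:linear}}\label{app:linear}

Choose $\gamma>0$ such that $\delta'=\delta+\gamma<1$ and $r<(1-\delta')/(2-\delta')$. Take $t$ large, and then take $D$ large and even. Let $\sigma=\lceil\delta'D/2\rceil+1$, and let $\FF$ be a finite field of characteristic $2$ with $|\FF|>4^D$.

We first construct an inner code. Pick independent uniform subspaces $R_1,\dots,R_D,R'_1,\dots,R'_D\subseteq\FF^D$ of codimension $\sigma$. Let $P$ be the space of $D\times D$ matrices whose $e$-th row lies in $R_e$ and whose $e$-th column lies in $R'_e$, for all $e$. Then $\dim_\FF P\ge D(D-2\sigma)$.

A matrix with $a$ nonzero rows and $a'$ nonzero columns lies in $P$ with probability at most $|\FF|^{-\sigma(a+a')}$. Given these rows and columns, there are at most $|\FF|^{aa'}$ such matrices. If $a+a'\le2\delta'D$, then $aa'\le(a+a')^2/4\le(\sigma-1)(a+a')$. A union bound over the $4^D$ choices of rows and columns lets us fix $P$ such that every nonzero element has $a+a'>2\delta'D$.

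Now we encode $x\in P^n$. Let each partition in Lemma~\ref{lem:base} have $n'$ blocks. For each partition, connect its blocks to $n'$ new symbols by an $(n',D)$-expander. A block of the first partition sends along its $e$-th edge the $e$-th rows of all its matrices $x_i$, as elements of $R_e$. A block of the second partition does the same with columns. This defines an injective linear map $E$ with $2n'$ output symbols, each of dimension $D(D-\sigma)n/n'$. The code is $E(C\otimes P)$.

\begin{proof}[Proof of rate]
The rate is at least $(1-40/t)(D-2\sigma)/(2D-2\sigma)$. This tends to $(1-\delta')/(2-\delta')>r$ as $t$ and $D$ grow.
\end{proof}

\begin{proof}[Proof of distance]
Let $0\ne x\in C\otimes P$. For $j=1,2$, let $\tau_j$ be the fraction of nonzero symbols of $E(x)$ among those attached to partition $j$. Call a block of partition $j$ exceptional if more than $(\tau_j+\gamma)D$ of its edges lead to nonzero symbols. By \eqref{eq:mixing}, the fraction of exceptional blocks is at most $4/(\gamma^2D)<\delta_t/2$. So some $i$ with $x_i\ne0$ lies in no exceptional block. Counting the nonzero rows and columns of $x_i$ gives $2\delta'<\tau_1+\tau_2+2\gamma$. Hence $(\tau_1+\tau_2)/2>\delta$.
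\end{proof}

\begin{proof}[Proof of locality and soundness]
Each matrix entry is stored twice, and we test that the copies agree. For a row $R$ of $H$ inside a block of the first partition and for each $e$, we test that the $e$-th rows of the $x_i$ with $i\in R$ sum to zero. This reads one symbol. For the second partition we use columns.

Given a word $y$, let $x_i$ be the stored matrix if its two copies agree, in which case $x_i\in P$. Otherwise let $x_i=0$, which happens for at most $\viol(y)$ indices. Only the symbols that store parts of these matrices can differ from $E(x)$. A row of $H$ that avoids these indices is violated by $x$ only if one of its own tests fails. So \eqref{eq:transfer} holds and Lemma~\ref{lem:transfer} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:alphabet}}\label{app:alphabet}

We replace the Gram matrix by a shorter certificate. The idea is to insert the terms of a parity check into a hash table with open addressing. The set of occupied slots nearly determines their sum, and the absence of collisions is a pairwise condition. To preserve the distance, the tests must accept only one certificate for each input.

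\subsection{A certificate for one equation}

Let $b$ be large, and set $t=2^{b-2}$ and $f=\lceil6t/b\rceil$.

\begin{lemma}\label{lem:hash}
There are vectors $a_{i,k}\in\FF_2^b$ for $i\in[t]$ and $k\in[b]$, distinct for each fixed $i$, with the following property. For every $S\subseteq\FF_2^b$ with $|S|\le t$, fewer than $f$ indices $i$ admit an $x$ such that $x+a_{i,k}\in S$ for all $k$.
\end{lemma}

\begin{proof}
For each $i$ independently, sample the $b$ vectors without replacement. For fixed $S$ and $i$, such an $x$ exists with probability at most $2^b4^{-b}$. The failure probability is therefore at most $2^{4t}\,2^t\,2^{-bf}<1$.
\end{proof}

Consider an equation $x_1+\dots+x_\rho=0$ in $\FF_2^b$ with $\rho\le t$. We process $i=1,\dots,\rho$ in order. Let $k_i$ be the least $k$ for which the slot $x_i+a_{i,k}$ is still free, and give this slot to $i$. If there is no such $k$, set $k_i=b+1$ and say that $i$ overflows. The probes of $i$ are the vectors $x_i+a_{i,k}$ with $k\le\min(k_i,b)$. Let $S$ be the final set of occupied slots. By Lemma~\ref{lem:hash}, fewer than $f$ indices overflow.

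We record the outcome on a sequence of pages, and assign to each page a value in $\FF_2^b\times\ZZ\times\ZZ$.
\begin{itemize}
\item The choice pages list $k_1,\dots,k_\rho$, with $\lfloor b/\lceil\log(b+1)\rceil\rfloor$ entries per page. An entry contributes $(a_{i,k_i},1,0)$ to the value if $k_i\le b$, and $(0,0,1)$ otherwise.
\item The slot pages list the indicator vector of $S$, with $b$ bits per page. Each occupied slot $s$ contributes $(s,-1,0)$.
\item The $f$ overflow pages list the pairs $(i,x_i)$ for the overflowing indices, one per page, in increasing order of $i$ and followed by blank pages. A pair contributes $(x_i,0,-1)$.
\end{itemize}
There are $O(t\log b/b)$ pages, and their values sum to $(\sum_ix_i,0,0)$. A cell consists of a page together with the sum of the values up to and including that page. The two integer coordinates lie in $[-2^b,2^b]$, so a cell fits in $6b$ bits.

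Suppose that the $i$-th data symbol holds $(x_i,k_i)$ and that each cell is a separate symbol. We use the following tests. Each reads at most two symbols, and also checks that they have the right format.
\begin{enumerate}
\item For each $i$, the number $k_i$ agrees with its copy on the choice page.
\item For each $i$ and each slot page, all probes of $i$ covered by the page are marked as occupied.
\item For each $i<j$, if $k_j\le b$, then $x_j+a_{j,k_j}$ is not a probe of $i$.
\item For each $i$ and each overflow page, if the page reads $(i,x)$, then $k_i=b+1$ and $x=x_i$. Consecutive overflow pages have strictly increasing indices, with blank pages last.
\item The sum in each cell is the sum in the previous cell, or $0$ for the first cell, plus the value of its page. The sum in the last cell is $(0,0,0)$.
\end{enumerate}

\begin{lemma}[Unique certificate]\label{lem:cert}
All these tests pass if and only if $\sum_ix_i=0$ and the numbers $k_i$ and the cells are those defined above.
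\end{lemma}

\begin{proof}
The true certificate passes the tests when $\sum_ix_i=0$. For test 3, note that all probes of $i$ are occupied after step $i$, while $j$ takes a free slot.

Conversely, suppose that all tests pass. Let $S$ be the set marked on the slot pages. By test 3, the slots $x_i+a_{i,k_i}$ with $k_i\le b$ are distinct. By test 2, they lie in $S$. By test 1 and the second coordinate in test 5, they make up all of $S$.

Thus a probe $x_i+a_{i,k}$ with $k<k_i$ is the slot of some $j$. We have $j\ne i$ because the vectors $a_{i,k}$ are distinct, and test 3 excludes $j>i$. So each such probe is taken by an earlier index, while the slot of $i$ is not. By induction on $i$, the numbers $k_i$ are those of the greedy procedure.

Test 4 and the third coordinate in test 5 now show that the overflow pages are correct. Hence all cells are correct, and the first coordinate in test 5 gives $\sum_ix_i=0$.
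\end{proof}

\subsection{The code}

\begin{proof}[Proof of Theorem~\ref{thm:alphabet}]
First let $w=2$. Let $b$ be the largest integer with $2^{6b}(b+1)^{120}\le q$, so $\log q=6b+O(\log b)$. Take the base code with $t=2^{b-2}$, and let $U=(\FF_2^b)^6$. Each row of $H$ gives six equations over $\FF_2^b$, and each coordinate takes part in $120$ equations.

For $x\in U^n$, the word $E(x)$ has one data symbol for each coordinate $i$, which holds $x_i$ and its $120$ choices. These are followed by the cells of all equations. The number of cells is at most $(240n/t)\cdot O(t\log b/b)=O(n\log b/b)$. So $E(C\otimes U)$ has distance at least $\delta_tn$, and its rate is at least
\[
\frac{(1-40/t)\,6b}{(1+O(\log b/b))\log q}=1-O\Big(\frac{\log\log q}{\log q}\Big).
\]

We use the tests above for every equation. Given $y$, read $x$ from the data symbols, using $0$ where the format is wrong. At most $\viol(y)$ equations have a failed test. By Lemma~\ref{lem:cert}, $x$ satisfies all other equations, and $y$ agrees with $E(x)$ on every symbol that takes part in no failed equation. This proves \eqref{eq:transfer}. A change in one coordinate of $x$ affects a bounded number of symbols, so Lemma~\ref{lem:transfer} gives constant soundness.

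For general $w$, apply this result to the alphabet of size $Q=q^{\lfloor w/2\rfloor}$, which satisfies $\Lambda/3\le\log Q\le\Lambda$. Then write each letter as $\lfloor w/2\rfloor$ letters of the original alphabet. The rate is unchanged, the locality is at most $w$, and the relative distance and soundness remain constant.
\end{proof}

\section{Proof of Theorem~\ref{thm:binary}}\label{app:binary}

We pad the base code with zeros and apply a random sparse triangular change of coordinates. Its inverse is also sparse, so testability is preserved. Layers of sparse parity bits appear in \cite{Spielman,HA}, and our counting follows Gallager \cite{Gallager}.

\subsection{Parameters}

Let $\rho=1-h(\delta)$. The hypothesis gives $\rho>\eta(1-\rho)$, so $\rho\ge\eta/2$. We have $\delta/h(\delta)<1/2$, and there is an absolute constant $c_1\in(0,1]$ with
\begin{equation}\label{eq:slack}
h\big(\delta/h(\delta)\big)\le1-c_1\rho .
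\end{equation}
Indeed, the ratio $(1-h(\delta/h(\delta)))/(1-h(\delta))$ is continuous and positive on $(0,1/2)$, and it tends to $1$ at both ends. At the right end this holds because $\delta=1/2-x$ gives $\delta/h(\delta)=1/2-x+O(x^2)$.

Set $\beta=c_1h(\delta)/100$ and $t=\lceil2000/\beta\rceil$. We will use the bounds $x\log(1/x)\le h(x)\le x\log(e/x)$. They give a small absolute constant $c_2$ such that $\theta=c_2\delta\le1/8$ satisfies $h(\theta)\le\beta/128$. They also give a large absolute constant $c_3$ such that $k=\lceil c_3\delta^{-1}\log(2/\eta)\rceil$ satisfies
\begin{equation}\label{eq:k}
k\ge t,\qquad\frac{\delta_t}{k+2}\ge k^{-10},\qquad\log(ek^{10})\le\frac{\beta k}{128},\qquad\xi:=2e^{-k\theta}\le\frac{c_1\eta}{8}.
\end{equation}
For the third inequality, it suffices by monotonicity to check $k=c_3/\delta$, where $\beta k\ge c_1c_3\log(1/\delta)/100$. It follows that
\begin{equation}\label{eq:entropy}
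h(\omega)\le\frac{\beta}{128}\min(k\omega,1)\qquad\text{for }k^{-10}\le\omega\le\theta .
\end{equation}

\subsection{Construction}

Take the base code $C$ with parameter $t$. Let $L_0$ be an information set and let $K=|L_0|\ge n/2$. At most $40n/t$ coordinates lie outside $L_0$.

For each row of $H$, introduce new bits for the successive partial sums of its coordinates outside $L_0$. Replace the row by the checks that define these bits, together with one check that equates the last partial sum with the sum of the row's coordinates in $L_0$. Now each check has at most $t$ coordinates in $L_0$ and at most $3$ outside. For large $n$, the number of coordinates outside $L_0$ is at most $21\cdot40n/t\le\mu:=\lfloor\beta K\rfloor$.

Next, pad the code with zeros to length $N=\lfloor K/(1-(1+\eta)h(\delta))\rfloor$, using one check of weight $1$ for each zero. Call the result $C'=\ker H'$. Lemma~\ref{lem:transfer} gives $\dist(x,C')\lesssim|H'x|$. Let $M=N-K$. For large $n$ we have $K\le\rho N$ and
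\begin{equation}\label{eq:sizes}
M\ge(1+\eta/2)h(\delta)N,\qquad\beta K\le c_1\rho M/100 .
\end{equation}
Split the $M$ coordinates outside $L_0$ into levels $L_1,\dots,L_{21}$ of size $\mu$ and a last level $L_{22}$. We do this so that $L_2,\dots,L_{22}$ contain only padding.

For each pair $i<j$, we independently sample a matrix $B_{ji}\in\FF_2^{L_j\times L_i}$. Form a list consisting of the elements of $L_i$ and $|L_i|$ blanks. Concatenate independent random orderings of this list, and truncate the result to $k|L_j|$ entries. Give $k$ consecutive entries to each row. The row is the sum of the unit vectors of its nonblank entries. The number of orderings used is bounded independently of $n$, and it bounds the column weight. For $B_{10}$ it is at most $k$.

Let $B$ be the strictly block triangular matrix with these blocks, and let $\Phi=I+B$. Our code is
\[
Z=\ker(H'\Phi)=\Phi^{-1}C'.
\]

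\subsection{Analysis}

\begin{proof}[Proof of rate, locality and soundness]
The dimension of $Z$ is $K$, so its rate is at least $1-(1+\eta)h(\delta)$. Each row of $H'\Phi$ has weight at most $\max(t+3(k+1),22k+1)\le23k$. The matrix $\Phi^{-1}=\sum_{j=0}^{22}B^j$ has bounded column weight. Therefore $\dist(z,Z)\lesssim\dist(\Phi z,C')\lesssim|H'\Phi z|$.
\end{proof}

For $z\in\FF_2^N$, let $\omega_i$ be the fraction of ones of $z$ in $L_i$, and let $\omega_j^*=\max_{i\le j}\omega_i$.

\begin{lemma}[Independent model]\label{lem:indep}
Fix $z$. The probability of any event about $Bz$ is at most $\mathrm{poly}(N)$ times its probability in a model where the bits $(Bz)_p$ are independent and
\[
0\le\EE(-1)^{(Bz)_p}\le e^{-k\omega^*_{j-1}}\qquad\text{for }p\in L_j,\ j\ge1 .
\]
\end{lemma}

\begin{proof}
Read $z$ along one random ordering, with blanks read as $0$. This gives a uniform string of length $2|L_i|$ and weight $\omega_i|L_i|$. It is distributed as independent Bernoulli$(\omega_i/2)$ bits conditioned on their most likely weight, which is an event of probability at least $1/(2N+1)$. The number of orderings is bounded, so removing the conditioning costs a factor $\mathrm{poly}(N)$. Afterwards the bits $(Bz)_p$ are independent, and $\EE(-1)^{(Bz)_p}=\prod_{i<j}(1-\omega_i)^k$.
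\end{proof}

Since $\Phi z$ and $z$ agree on the information set $L_0$, a fixed $z$ lies in $Z$ exactly when $Bz$ takes one prescribed value. On a level $L_j$ with $j\ge2$, the requirement is $(Bz)|_{L_j}=z|_{L_j}$.

\begin{lemma}[Some level is dense]\label{lem:dense}
Except with probability exponentially small in $N$, every nonzero $z\in Z$ has $\omega^*_{21}\ge\theta$.
\end{lemma}

\begin{proof}
The word $\Phi z$ has weight at least $\delta_tn$ on $L_0\cup L_1$. This weight is at most $(k+2)\omega_1^*n$. So $\omega_1^*\ge k^{-10}$ by \eqref{eq:k}.

Fix $1\le j\le20$ and $\omega\in[k^{-10},\theta)$, and let $\nu=\min(k\omega,1)$. By \eqref{eq:entropy}, at most $2^{2Kh(\omega)}\le2^{\nu\beta K/64}$ strings on $L_0\cup\dots\cup L_j$ have $\omega_j^*=\omega$. The restriction $(Bz)|_{L_{j+1}}$ depends on $z$ only through this string. In the independent model, each of its bits equals $1$ with probability at least $(1-e^{-k\omega})/2\ge\nu/4$. By the Chernoff bound, its weight is below $\nu\mu/8$ with probability at most $e^{-\nu\mu/32}$.

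We take a union bound over these strings, over $j$, and over the $O(N)$ possible values of $\omega$. Except with exponentially small probability, every $z\in Z$ with $k^{-10}\le\omega_j^*<\theta$ then has
\[
\omega_{j+1}\ge\tfrac18\min(k\omega_j^*,1)\ge\min(\sqrt k\,\omega_j^*,\theta).
\]
Twenty such steps lead from $\omega_1^*\ge k^{-10}$ to $\omega_{21}^*\ge\theta$.
\end{proof}

\begin{proof}[Proof of distance]
By Lemma~\ref{lem:dense}, it suffices to bound the expected number of $z\in Z$ with $|z|\le\delta N$ and $\omega_{21}^*\ge\theta$. We work in the independent model. If $\omega^*_{j-1}\ge\theta$, then each bit of $Bz$ in $L_j$ takes its prescribed value with probability at most $(1+e^{-k\theta})/2\le2^{-(1-\xi)}$.

First consider the words with $\omega_0\ge\theta$. There are at most $2^{h(\delta)N}$ of them, and the estimate applies to all $M$ bits. By \eqref{eq:k} and \eqref{eq:sizes}, the expected number in $Z$ is at most
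\[
2^{h(\delta)N-(1-\xi)M}\le2^{-\eta h(\delta)N/4}.
\]

Next consider the words with $\omega_0<\theta$. Since $\delta N/M\le\delta/h(\delta)$, \eqref{eq:slack} shows that there are at most $2^{\beta K+(1-c_1\rho)M}$ of them. The estimate applies to the $M-21\mu$ bits of $L_{22}$. Using \eqref{eq:sizes} and $\xi\le c_1\rho/4$, the expected number in $Z$ is at most
\[
2^{22\beta K+\xi M-c_1\rho M}\le2^{-c_1\rho M/2}.
\]

Both bounds remain exponentially small after multiplication by the factor in Lemma~\ref{lem:indep}. So $Z$ has relative distance at least $\delta$ with probability tending to $1$.
\end{proof}

\end{document}
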